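# The qKZB heat equation and SL(3,ℤ) relations for all weights and in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Felder–Varchenko conjecture that the elliptic hypergeometric solutions of the qKZB equations satisfy the qKZB heat equation, and we compute the constant. We also prove their modular relations and inversion formula for any number of integration variables. These identities were known for one-dimensional integrals. The heat and modular relations follow from one theorem, which applies to every simple Lie algebra.

## 1. Introduction

Felder, Tarasov and Varchenko [FTV] solved the $\mathfrak{sl}_2$ qKZB equations with highest weights $\Lambda_1+\dots+\Lambda_n=2m$ by $m$-dimensional integrals $u_{\mathbf{ij}}(\lambda,\mu,\tau,p,\eta)$. In 1998 Felder and Varchenko [FV1, §3] conjectured that $u$ satisfies a quadratic integral identity, the qKZB heat equation. The best previous results are the following.

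- For $m=1$, Felder and Varchenko [FV2] proved the heat equation, two modular relations and an inversion formula. They interpreted these as an $SL(3,\mathbb Z)$ symmetry and called the case $m>1$ "a challenging open problem".
- Etingof and Varchenko [EV] proved the trigonometric heat equation and orthogonality for traces of $U_q(\mathfrak g)$-intertwiners. They list the elliptic case, for $m>1$ and for higher rank, as open.
- Sun [S] identified $u$ with a trace for $U_q(\widehat{\mathfrak{sl}}_2)$ when $m=n=1$, as a step towards the conjecture.

To our knowledge, the elliptic identities have not been proved for any $m>1$. In the next statement $Q_{\mathbf l}$ is the elliptic Shapovalov form of [FV1] and $\alpha(\mu)=e^{-\pi i\mu^2/4\eta}$. The definitions of $u$ and $Q$ are recalled in §6.

**Theorem 1.** Let $m,n\ge1$ and $\operatorname{Im}\tau,\operatorname{Im}p>0$. Let the parameters be generic subject to $\sum\Lambda_r=2m$.

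(a) *Heat equation.* If $\operatorname{Im}\eta<0$, then for almost every real $\epsilon$
$$\alpha(\lambda)\alpha(\nu)\int_{\epsilon+\eta\mathbb R}\sum_{\mathbf l}u_{\mathbf{il}}(\lambda,\mu,\tau,\tau+p)\,Q_{\mathbf l}(\mu,\tau+p)\,u_{\mathbf{lj}}(-\mu,\nu,\tau+p,p)\,\alpha(\mu)\,d\mu=C_m\,u_{\mathbf{ij}}(\lambda,\nu,\tau,p),$$
where
$$C_m=m!\,(-2\pi i)^m\,e^{-2\pi i\eta m(m+1)}\,\frac{2\eta}{\sqrt{i\eta}} .$$

(b) *Inversion.* If $4m|\operatorname{Im}\eta|<\operatorname{Im}p$ and $\lambda+\nu=-4\eta\ell$ with $\ell\in\mathbb Z$, then
$$\int_{p/2}^{p/2+1}\sum_{\mathbf l}u_{\mathbf{il}}(\lambda,\mu,\tau,p,\eta)\,Q_{\mathbf l}(\mu,p,\eta)\,u_{\mathbf{jl}}(\nu,-\mu,\tau,p,-\eta)\,d\mu=\frac{(m!)^2(2\pi)^{2m}\,\delta_{\ell0}\,\delta_{\mathbf{ij}}}{Q_{\mathbf j}(\nu,\tau,\eta)} .$$

Part (a) is the conjecture, and $1/C_1$ is the constant found in [FV2]. Part (b) extends the delta-function identity of [FV2, §5.4], written in terms of Fourier coefficients.

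Our main result, Theorem 2, contains (a) and the modular relations. It holds in every rank.

The proof writes the Shapovalov kernel as a conjugate $D*1_z*D^{-1}$ in a shuffle algebra. Integration acts as a twisted trace, so $D$ can be moved to the other end, where it cancels $D^{-1}$. All residues met during this move also cancel, except the deepest one. That residue is the right-hand side.

For $m=1$ this is the argument of [FV2]. The shuffle product is of Feigin–Odesskii type [FO]. Our formula for the kernel is an elliptic version of the sum formula for scalar products of Bethe vectors [K, HLPRS].

## 2. The main theorem

### Special functions

Put $\mathbf e(x)=e^{2\pi ix}$ and $\mathbb N=\{0,1,\dots\}$. Let $\theta(x,\tau)$ be the odd Jacobi theta function, and let
$$\theta_0(x,\tau)=\prod_{j\ge0}(1-\mathbf e(x+j\tau))(1-\mathbf e((j+1)\tau-x))=\text{const}\cdot e^{\pi ix}\theta(x,\tau),$$
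$$\Gamma(x,\tau,p)=\prod_{j,k\ge0}\frac{1-\mathbf e((j+1)\tau+(k+1)p-x)}{1-\mathbf e(x+j\tau+kp)} .$$
We use the following identities ([FV3], [FV2, App. A]):
$$\Gamma(x+p,\tau,p)=\theta_0(x,\tau)\Gamma(x,\tau,p),\qquad \frac1{\Gamma(x,\tau,p)\Gamma(-x,\tau,p)}=\text{const}\cdot\theta(x,\tau)\theta(x,p),\tag{1}$$
$$\Gamma(x,\tau,p)=\Gamma(x+\tau,\tau,\tau+p)\,\Gamma(x,\tau+p,p),\tag{2}$$
$$\Gamma\Big(\frac x\tau,-\frac1\tau,\frac p\tau\Big)=e^{\pi iq(x)}\,\Gamma\Big(\frac{x-\tau}p,-\frac1p,-\frac\tau p\Big)\Gamma(x,\tau,p),\tag{3}$$
where
$$q(x)=\frac{2x^3-3(\tau+p-1)x^2+(\tau^2+p^2+3\tau p-3\tau-3p+1)x}{6\tau p}+\text{const}.$$
We also use $\theta(x/p,-1/p)=\text{const}\cdot e^{\pi ix^2/p}\theta(x,p)$.

### Data

Fix a finite set $I$ of colours, a complex symmetric matrix $h=(h_{aa'})_{a,a'\in I}$, and sites $z=(z_1,\dots,z_n)$ with weights $b_r\in\mathbb C^I$. Put $b=\sum b_r$.

A set $t$ of variables has *type* $d\in\mathbb N^I$ if it contains $d_a$ variables of colour $a$. Put $m=\sum d_a$ and $d!=\prod d_a!$. Let $|t|\in\mathbb C^I$ be the vector of sums of the variables of each colour, and put $X_\lambda(t)=\mathbf e(\lambda\cdot|t|)$. The data are *balanced* if
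$$hd+b=0.$$

Let $\mathcal P$ be the set of unordered pairs $\{x,y\}\subset t\cup z$ that are not contained in $z$. Put $h_{xy}=h_{aa'}$ for variables of colours $a,a'$, and $h_{xy}=b_{r,a}$ for a variable of colour $a$ and the site $z_r$.

For a simple Lie algebra with simple roots $\alpha_a$ and highest weights $\Lambda_r$, take
$$h_{aa'}=-\eta(\alpha_a,\alpha_{a'}),\qquad b_{r,a}=\eta(\Lambda_r,\alpha_a).\tag{4}$$
Balance is then the zero weight condition $\sum\Lambda_r=\sum d_a\alpha_a$.

A *cycle weight* is a number of one of the forms
$$h_{x_1x_2}+\dots+h_{x_lx_1}\ \ (l\ge2),\qquad z_r-z_{r'}+h_{z_rx_1}+h_{x_1x_2}+\dots+h_{x_lz_{r'}}\ \ (l\ge1),$$
with distinct $x_i\in t$. The data are *generic* if no cycle weight lies in $\mathbb Z+\mathbb Z\tau+\mathbb Zp$. They are *admissible* if every cycle weight in this group is zero. For arbitrary $\Lambda_r$, the data (4) are admissible when $(z,\eta)$ avoids countably many hyperplanes.

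### Hypergeometric pairings

For periods with $\operatorname{Im}(\omega'/\omega)>0$, write $\theta(x)=\theta(x/\omega,\omega'/\omega)$ and
$$\zeta_{\omega,\omega'}(x,y)=\frac{\theta(x-y+h_{xy})}{\theta(x-y)} .$$
When the arguments are sets we take the product over all pairs, omitting pairs of sites.

Let $W(\lambda;\omega,\omega')$ be the space of functions $f(t)$ such that:

- $f$ is symmetric in the variables of each colour;
- $f\prod_{\mathcal P}\theta(x-y)$ is entire;
- $f$ is $\omega$-periodic in each variable;
- $f$ is multiplied by $\mathbf e(-\lambda_a/\omega)$ when a variable of colour $a$ is shifted by $\omega'$.

This space is finite-dimensional and does not depend on $h$ or the $b_r$. We express the last two conditions by saying that $f$ has *multiplier* $\lambda$.

Given also $\omega''$ with $\operatorname{Im}(\omega''/\omega)>0$, write $\Gamma(x)=\Gamma(x/\omega,\omega'/\omega,\omega''/\omega)$ and
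$$\Phi(t)=\prod_{\mathcal P}\frac{\Gamma(x-y+h_{xy})\Gamma(y-x+h_{xy})}{\Gamma(x-y)\Gamma(y-x)},\qquad \langle f,g\rangle_{\omega;\omega',\omega''}=\frac1{d!}\int_{[0,\omega]^m}\Phi fg\,dt .$$
Here $f\in W(\lambda;\omega,\omega')$ and $g\in W(\nu;\omega,\omega'')$. By (1), the zeros of $\Phi$ cancel the poles of $fg$. The integral is taken literally when all $h_{aa'}/\omega$ and $(b_{r,a}\pm z_r)/\omega$ have positive imaginary part. Elsewhere it is defined by analytic continuation (§4).

For $t=t'\sqcup t''$, the first identity in (1) gives the *shift identity*
$$\Phi(t'+\omega',t'')\,\zeta_{\omega,\omega''}(z\cup t'',t'+\omega')=\Phi(t)\,\zeta_{\omega,\omega''}(t',z\cup t'').\tag{5}$$
The same holds with $\omega'$ and $\omega''$ exchanged.

### The kernel

Fix periods $(1,\sigma)$ and put $L=\mathbb Z+\mathbb Z\sigma$. From now on $\theta$ and $\zeta$ refer to these periods unless others are shown. Let
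$$F(x;\kappa)=\frac{\theta'(0)\theta(x+\kappa)}{\theta(x)\theta(\kappa)} .$$
For sets $t,s$ of the same type $k$, define $D=1$ if $k=0$, and recursively
$$D(t,s;\mu)=\sum_{i,j}F\big(t_i-s_j;\,k\cdot(\mu+hk)\big)\,\zeta(\hat t,t_i)\,\zeta(s_j,\hat s)\,D(\hat t-t_i,\hat s-s_j;\mu).\tag{6}$$
The sum is over $t_i,s_j$ of equal colour. Here $\hat t=t\setminus\{t_i\}$, $\hat s=s\setminus\{s_j\}$, and $\hat t-t_i$ is the translate of $\hat t$ by $-t_i$.

For balanced data and $t,s$ of type $d$, put
$$K(t,s;\mu)=\sum D(t',s';\mu)\,D(s'',t'';-\mu)\,\zeta(t',z\cup t'')\,\zeta(z,t'')\,\zeta(z\cup s'',s')\,\zeta(s'',z).\tag{7}$$
The sum is over splittings $t=t'\sqcup t''$, $s=s'\sqcup s''$ with $t',s'$ of equal type. Note that $K(t,s;\mu)=K(s,t;-\mu)$.

We show in §3 that $K=\sum K'\otimes K''\in W(\mu;1,\sigma)\otimes W(-\mu;1,\sigma)$, and in §6 that for $\mathfrak{sl}_2$ it is the Shapovalov kernel of [FV1]. Let $\mathcal W(\mu;1,\sigma)$ be the span of the functions $K(\cdot,s;\mu)$, for $\mu$ not a pole of $K$. Define $\mathcal W$ for other periods by rescaling.

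### Statement

Let $\operatorname{Im}\tau,\operatorname{Im}p>0$ and $Z=\sum z_rb_r$. We treat two cases together. In case (M) we assume $\operatorname{Im}(p/\tau)>0$.

| | (H): heat | (M): modular |
|---|---|---|
| $\sigma$ | $\tau+p$ | $p$ |
| $c$ | $1$ | $\tau/p$ |
| $v$ | $\lambda-\nu$ | $(p\lambda-\nu-2Z)/\tau$ |
| sector $\mathcal S$ | $\operatorname{Im}y>0$ | $\operatorname{Im}y>0,\ \operatorname{Im}(y/p)>0$ |

Put
$$G(\mu)=\exp\Big(\frac{\pi ic}2(\mu+v)\cdot h^{-1}(\mu+v)\Big).$$
We integrate over a cycle $M$ of one of two kinds.

**(A)** $|I|=1$, $h\in\mathcal S$, and $M=\mu_0+h\mathbb R$ with $\mu_0$ outside a null set.

**(B)** $M=\mu_0+\varpi\mathbb R^I$. Here $\varpi\in L$ satisfies $\operatorname{Im}(c\varpi^2/y)>0$ for some $y\in\mathcal S$, and $k\cdot\mu_0\notin L+\mathbb R\varpi$ for $0\ne k\le d$. The matrix $h$ is sufficiently small, and $\operatorname{Im}(c\varpi^2h^{-1})$ is positive definite.

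Lattice directions are dense. So (B) covers the data (4) for small $-\eta$ on any given ray in $\mathcal S$. Let $\mathcal G=\int_MG\,d\mu$, a Gaussian integral that is independent of $v$.

**Theorem 2.** Let the data be balanced and generic, and let $f\in W(\lambda;1,\tau)$.

(H) For $g\in W(\nu;1,p)$,
$$\int_MG(\mu)\sum\langle f,K'\rangle_{1;\tau,\tau+p}\,\langle K'',g\rangle_{1;\tau+p,p}\,d\mu=(-2\pi i)^m\,\mathcal G\;\mathbf e\Big(-\sum_{\mathcal P}h_{xy}\Big)\,\langle f,g\rangle_{1;\tau,p}.$$

(M) For $g\in W(\nu;p,-\tau)$,
$$\int_MG(\mu)\sum\langle f,K'\rangle_{1;\tau,p}\,\langle X_{-\mu/p}K'',g\rangle_{p;-1,-\tau}\,d\mu=(-2\pi i)^m\,\mathcal G\,e^{-\pi i\psi/3\tau p}\,\langle X_{\lambda/\tau}f,X_{-\nu/p\tau}\,g\rangle_{\tau;-1,p},$$
where $\psi=6\sum_r(d\cdot b_r)z_r^2+\sum_{\mathcal P}P(h_{xy})$ and
$$P(y)=2y^3+3(\tau-p+1)y^2+(\tau^2+p^2+3\tau p+3\tau-3p+1)y .$$

Both identities also hold for balanced admissible data, provided $f$ and $g$ lie in the subspaces $\mathcal W$.

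In (M), multiplication by the factors $X$ is the modular transformation between the spaces $W$. Thus (M) extends the first modular relation of [FV2], in a basis-free form. The second relation follows by exchanging $\tau$ with $p$ and using $K(t,s;\mu)=K(s,t;-\mu)$.

**Scope.** In higher rank we take (7) as the definition of the Shapovalov kernel, and $\eta$ is small. We prove inversion only for $\mathfrak{sl}_2$. We do not extend to $m>1$ the function spaces on which [FV2] realizes these identities as a connection.

## 3. Properties of the kernel

We use one elementary fact repeatedly.

**Vanishing principle.** Let $A(t)$, with $t$ of type $k$, have multiplier $\lambda$ with $k\cdot\lambda\notin L$. If $y\mapsto A(t+y)$ is entire for generic $t$, then $A=0$. Indeed, all Fourier coefficients of this function of $y$ vanish.

**Lemma 3.** The function $D$ of type $k$ has the following properties.

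1. It is symmetric in each colour of $t$ and of $s$, and invariant under simultaneous translation. Its multiplier is $\mu+hk$ in $t$ and $-\mu-hk$ in $s$.
2. Its poles in $t,s$ are simple. They lie at $t_i-s_j\in L$ for equal colours, and at $t_i-t_j\in L$ or $s_i-s_j\in L$ for different colours. Its remaining poles are cancelled by $\prod_{0\ne k'\le k}\theta(k'\cdot(\mu+hk'))$.
3. With $x=s_j$,
$$\operatorname{Res}_{t_i=x}D(t,s;\mu)=\zeta(\hat t,x)\,\zeta(x,\hat s)\,D(\hat t,\hat s;\mu).\tag{8}$$
4. For $l,l'\in\mathbb Z^I$, we have $D(t,s;\mu+l'+\sigma l)=X_{-l}(t)X_l(s)D(t,s;\mu)$.

*Proof.* Use induction on $k$. Symmetry, translation invariance and the assertion on the remaining poles are clear from (6).

Each term of (6) has the stated multipliers. For variables other than $t_i,s_j$ this is immediate. Let $t_i$ have colour $a$, and let $\hat k$ be the type of $\hat t$. Shifting $t_i$ by $\sigma$ gives the factor
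$$\mathbf e\big(-k\cdot(\mu+hk)+(h\hat k)_a+\hat k\cdot(\mu+h\hat k)\big)=\mathbf e(-(\mu+hk)_a).$$
Shifting $s_j$ gives the inverse factor.

The term $(i,j)$ has extra poles at $y:=t_l-t_i-s_r+s_j\in L$. By (8) for smaller types, its residue at $y=0$ is
$$F(t_i-s_j)\,\zeta(t_l,t_i)\zeta(t_i,t_l)\,\zeta(\tilde t,\{t_i,t_l\})\,\zeta(\{s_j,s_r\},\tilde s)\,D(\tilde t-t_i,\tilde s-s_j),$$
where $\tilde t,\tilde s$ are the other variables. On $y=0$ this is symmetric under $(i,j)\leftrightarrow(l,r)$. That exchange reverses the sign of $y$, so the pole cancels against the term $(l,r)$. Its lattice translates cancel because the multipliers agree.

A symmetric function cannot have a simple pole at $t_i=t_l$ when the colours agree. This proves 2. Only the term $(i,j)$ is singular at $t_i=s_j$, which gives 3.

By induction, the two sides of 4 have the same multipliers and the same residues (8). They agree by the vanishing principle. ∎

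Now allow unbalanced data. A *kernel* with sites $z$ is a family of colour-symmetric functions $A(t,s;\mu)$, one for each type $k$. Its *charge* in type $k$ is $\chi=hk+b$. For kernels with sites $z'$ and $z''$, define
$$(A*B)(t,s;\mu)=\sum A(t',s';\mu)\,B(t'',s'';\mu+2\chi')\,\zeta(t'\cup z',t''\cup z'')\,\zeta(s''\cup z'',s'\cup z').$$
The sum is as in (7), and $\chi'$ is the charge of the first factor. This product is associative. It preserves the property of having multiplier $\mu+\chi$ in $t$ and $-\mu-\chi$ in $s$, term by term.

Let $1_z$ be the kernel with sites $z$ that equals $1$ in type $0$ and vanishes in other types. Put
$$\bar D(t,s;\mu)=D(s,t;-\mu-2hk),\qquad K_z=D*1_z*\bar D .$$
In the balanced type $d$, the kernel $K_z$ is (7).

**Proposition 4.** The kernel $K_z$ has no poles at $t_i-s_j\in L$. Hence it lies in $W(\mu+\chi)\otimes W(-\mu-\chi)$. Moreover
$$D*\bar D=\bar D*D=1,\qquad K_z=K_{z_1}*\dots*K_{z_n}.\tag{9}$$

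*Proof.* In every term of $K_z$, the factors $D$ are $D(t',s';\mu)$ and $D(s'',t'';-\mu-2\chi)$, where $\chi$ is the total charge. A pole at $t_i=s_j=x$ occurs only when both variables lie in the first block or both lie in the second.

Fix the splitting of the other variables. By (8), the first possibility gives the corresponding term of $K_z(\hat t,\hat s)$, with these same dynamical arguments, multiplied by
$$\zeta(\hat t',x)\,\zeta(x,\hat t'')\,\zeta(x,\hat s')\,\zeta(\hat s'',x)\,\zeta(x,z)\,\zeta(z,x).$$
The second possibility gives the negative of this. So there is no pole at $t_i=s_j$, and by quasi-periodicity none at its translates.

If $z$ is empty, the vanishing principle now gives $D*\bar D=1$. The kernel $D$ equals $1$ in type $0$, so it is invertible, and $\bar D*D=1$. The last formula follows from $1_z=1_{z_1}*\dots*1_{z_n}$. ∎

## 4. Analytic continuation

The next lemma is of a standard kind; compare [R, §10]. We need the explicit form of its conclusion.

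**Lemma 5.** Consider a finite directed graph on $\{0,\dots,m\}$ and set $t_0=0$. For $A$ entire and $1$-periodic in each variable, and $\operatorname{Im}y_E>0$, put
$$\mathcal I(A,y)=\int_{[0,1]^m}A(t)\prod_{E:\,i\to j}\Gamma(t_i-t_j+y_E,\tau,p)\,dt .$$
Then $\mathcal I$ extends meromorphically to all $y$. Call $y^0$ *regular* if no simple directed cycle has $\sum y_E^0\in\mathbb Z-\mathbb N\tau-\mathbb Np$. Near a regular point, $\mathcal I$ is a finite sum of integrals $\int A(t)B(t,y)\,dt$ over translates of $[0,1]^m$, with each $B$ holomorphic and independent of $A$.

*Proof.* The denominator of $\Gamma(x)$ is the product of the factors $1-\mathbf e(x+\rho)$ with $\rho\in\mathbb N\tau+\mathbb Np$. Order them by $\operatorname{Im}\rho$. Consider integrands in which, for each edge $E$, an initial segment of these factors has been cancelled. Let $\rho_E$ label the first remaining factor.

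Suppose $\sum\operatorname{Im}(y_E^0+\rho_E)>0$ on every directed cycle. Then there is a real vector $w$ with $w_0=0$ and $w_i-w_j+\operatorname{Im}(y_E^0+\rho_E)>0$ for every edge. (Decrease the edge lengths slightly and use shortest paths.) Translating the contour by $iw$ continues the integral to a neighbourhood of $y^0$.

Otherwise choose a simple cycle violating the inequality. Let $Y_1,\dots,Y_l$ be the functions $\mathbf e(t_i-t_j+y_E+\rho_E)$ on its edges, and insert
$$1=\frac1{1-Y_1\cdots Y_l}\sum_{j=1}^lY_1\cdots Y_{j-1}(1-Y_j).$$
The prefactor is independent of $t$, and it is finite at $y^0$ if $y^0$ is regular. In each summand one more factor is cancelled. The process terminates, because $\operatorname{Im}\rho_E$ is bounded on violating cycles. ∎

After rescaling, this defines the pairings for generic data. The next lemma treats admissible data. An element $f=\sum c_jK(\cdot,s^{(j)};\lambda)$ of $\mathcal W$ extends, by the same formula, to a holomorphic family over nearby balanced data.

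**Lemma 6.** For such a family $f$, the pairing $\langle f,g\rangle$ has a representation as in Lemma 5 near admissible data, for every $g\in W$. In particular it is holomorphic there.

*Proof.* Rescale the periods to $(1;\tau,p)$. For a total order $\prec$ on $t\cup\{z\}$, in which $z$ counts as one element, put
$$\Pi_\prec=\prod_{x\prec y}\theta_0(x-y+h_{xy},\tau).$$
Expand (7) using (6), and multiply by $\prod_{\mathcal P}\theta_0(x-y,\tau)$. Each term is some $\Pi_\prec$ times a function whose poles in $t$ all move with $s$. So at any given point of the space of $t$ and data, and for generic $s$, the germ lies in the ideal generated by the $\Pi_\prec$.

Ideals of germs are closed under locally uniform limits, so this also holds for $s=s^{(j)}$. On a Stein manifold, local membership in an ideal with finitely many global generators implies global membership. (For both facts see [H, Chs. VI–VII].) Hence
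$$f\prod_{\mathcal P}\theta_0(x-y,\tau)=\sum_\prec f_\prec\Pi_\prec ,$$
with $f_\prec$ entire and periodic in $t$, and holomorphic in the data.

By (1), the factor $\Pi_\prec$ adds $p$ to $y_E$ on every increasing edge. Every directed cycle contains such an edge. So admissible data are regular for each summand, and Lemma 5 applies. ∎

The representation is linear in $g$, and the roles of $f$ and $g$ can be exchanged. Thus on $\mathcal W\times\mathcal W$ the value of the pairing does not depend on the chosen families. The proof is unchanged if $f$ is multiplied by one of the nowhere vanishing factors $X$ in Theorem 2.

## 5. Proof of Theorem 2

Let $\Phi_1,\Phi_2,\Phi_3$ be the functions $\Phi$ of the three pairings in the theorem, in order. Let $\Gamma_1,\Gamma_2,\Gamma_3$ be their gamma functions. Put
$$\Psi(t,s;\mu)=G(\mu)\,\Phi_1(t)f(t)\,\Phi_2(s)g(s)$$
in case (H). In case (M), include the extra factor $X_{-\mu/p}(s)$.

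We integrate $t$ over $C_1=\mathbb R/\mathbb Z$ and $s$ over $C_2$, and use the following notation.

- In (H): $C_2=(\mathbb R+i\delta_0)/\mathbb Z$ with small $\delta_0>0$, and $\delta=-p$, $\sigma_2=\sigma$, $\omega_3=1$.
- In (M): $C_2=p\mathbb R/p\mathbb Z$, and $\delta=\tau$, $\sigma_2=-1$, $\omega_3=\tau$.

For $k\le d$, fix one splitting in (7) with $t',s'$ of type $k$. Let $T_k$ be $\Psi$ times the corresponding term, and put
$$J_k(\mu)=\frac1{(k!\,(d-k)!)^2}\int_{C_1^m\times C_2^m}T_k\,dt\,ds .$$
When the pairings are literal integrals, $\sum_kJ_k$ is the $\mu$-integrand in the theorem.

### Step 1. Rotation

Define
$$A_k(t,s;\mu+2hk)=\Psi(t,s;\mu+2hk)\,\zeta(z,t)\zeta(s,z)\;D(s'',t'';-\mu)D(t',s';\mu)\,\zeta(t'',t')\zeta(s',s'').$$
We claim that, for balanced data,
$$A_k(t'+\tau,t'',s'+\delta,s'';\mu+2hk)=T_k(t,s;\mu).\tag{10}$$
We have $G(\mu+2hk)/G(\mu)=\mathbf e(c\,k\cdot(\mu+v+hk))$. By (5), the factors $\Phi_1$ and $\zeta$ in $t$ agree on the two sides of (10).

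In case (H), the factors $\Phi_2$ and $\zeta$ in $s$ also agree by (5). The functions $f$, $g$ and $D(t',s')$ contribute $\mathbf e(-k\cdot\lambda)$, $\mathbf e(k\cdot\nu)$ and $\mathbf e(-k\cdot(\mu+hk))$. These cancel the ratio of Gaussians.

In case (M), the factor $D(t',s')$ is unchanged. Identity (5) for $\Phi_2$ involves
$$\zeta_{p,-1}(x,y)=\mathbf e\big((h_{xy}(x-y)+h_{xy}^2/2)/p\big)\,\zeta(x,y).$$
It therefore leaves the factor
$$\mathbf e\Big(\frac1p\sum_{x\in s',\ y\in z\cup s''}h_{xy}\big(2(y-x)-\tau\big)\Big)=\mathbf e\Big(\frac{2k\cdot(h|s|+Z)+\tau\,k\cdot hk}p\Big),$$
where we used $hd+b=0$. The function $X$ contributes $\mathbf e(-(2k\cdot h|s|+\tau k\cdot\mu+2\tau k\cdot hk)/p)$, and $fg$ contributes $\mathbf e(k\cdot(\nu/p-\lambda))$. The product of these three factors is $\mathbf e(-c\,k\cdot(\mu+v+hk))$. This proves (10).

### Step 2. Auxiliary sites

We want all weights to lie deep inside $\mathcal S$, so that the gamma functions have no poles near the contours. That contradicts balance, so we restore balance by adding sites.

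Choose a generic point $z_0$ close to $-(\tau+p)/2$ in case (H), or to $(1-p)/2$ in case (M). For arbitrary $h$ and $b_1,\dots,b_n$, add $N$ sites at $z_0$, each of weight
$$\varepsilon=-(hd+b)/N .$$
Multiply $f$ by $\zeta_{1,\tau}(z_0,t)^N$, and multiply $g$ by the analogous factor for its own periods. The multipliers become $\lambda-N\varepsilon$ and $\nu-N\varepsilon$. The enlarged data are balanced, and we use them through Step 4.

By (1), up to nowhere vanishing entire factors, an auxiliary site and a variable of colour $a$ contribute to $A_k$ the factor
$$\Gamma_1(x+\varepsilon_a)\,\Gamma_1(\varepsilon_a-x+\tau+\sigma),\qquad x=t_i-z_0,$$
or
$$\Gamma_2(x+\varepsilon_a-\delta)\,\Gamma_2(\varepsilon_a-x+\sigma_2),\qquad x=s_j-z_0 .$$
For small $\varepsilon$, the first is holomorphic on the closed strip between $C_1$ and $C_1+\tau$. The second is holomorphic on the closed strip between $C_2$ and $C_2+\delta$.

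Take the original weights deep inside $\mathcal S$, and then take $N$ large. The only poles of $A_k$ on the product of these strips are then the poles $t_i-s_j\in L$ of the two factors $D$.

In case (M) these poles meet the contours, but all integrals converge absolutely. Indeed, after the other poles are cancelled, $\Phi_1\Phi_2$ still contains the Vandermonde factors $\Delta(t)\Delta(s)$ for each colour in each block. Choose fundamental segments centred at the crossing point of the two lines. By Cauchy's determinant,
$$\frac{|\Delta(t)\Delta(s)|}{\prod_{i,j}|t_i-s_j|}\le\sum_{\pi}\prod_i\frac1{|t_i-s_{\pi(i)}|},$$
where $\pi$ runs over permutations. The function $1/|t-s|$ is integrable on a product of transversal segments. The same bound applies to the residues below.

### Step 3. Cancellation of residues

Put
$$\mathcal E(x)=\zeta(x,z)\,\zeta(z,x)\prod_{i\ne j}\zeta(x_i,x_j).$$
We prove the identity
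$$\sum_{k\le d}J_k(\mu-2hk)=\frac{(-2\pi i)^m}{d!}\int_{[0,\omega_3]^m}\Psi(x,x;\mu)\,\mathcal E(x)\,dx .\tag{11}$$

By (10), $J_k(\mu-2hk)$ is the normalized integral of $A_k(t,s;\mu)$ with $t'$ on $C_1+\tau$ and $s'$ on $C_2+\delta$. Move the variables $t'$ back to $C_1$, one at a time, for generic fixed $s$. Then move the remaining variables $s'$ back to $C_2$.

The only poles crossed are those of $D(t',s')$. After a residue is taken at $t_i=s_j=x$, no other variable has a pole at $x+L$. This holds because the poles of the factors $\zeta$ in (8) are cancelled by $\Phi_1\Phi_2$.

Each residue contributes $-2\pi i\int_\gamma dx\,\operatorname{Res}_{t_i=s_j=x}$, for the following path $\gamma$.

- In case (H), the first move crosses no pole. The second gives $\gamma=[0,1]$.
- In case (M), let $\beta$ be the point where $\tau+p\mathbb R$ meets $\mathbb R$. Unfolding by periodicity, the first move gives the segment $[\beta,\tau]$ and the second gives $[0,\beta]$. Their union is $\gamma$. It can be deformed to $[0,\tau]$ inside both strips.

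There are $k!^2/(r!\,(k-r)!^2)$ partial matchings of type $r$ between $t'$ and $s'$. Write $x$ for the matched variables and $\hat t,\hat s$ for the rest of $t',s'$. Put $\bar t=\hat t\cup t''$ and $\bar s=\hat s\cup s''$. By (8), the residue is the product of
$$\Psi(\bar t\cup x,\bar s\cup x;\mu)\,\mathcal E(x)\,\zeta(z,\bar t)\zeta(\bar s,z)\,\zeta(\bar t,x)\zeta(x,\bar s)\tag{12}$$
and
$$\bar D(t'',s'';\mu-2hd)\,D(\hat t,\hat s;\mu-2hk)\,\zeta(t'',\hat t)\,\zeta(\hat s,s'').\tag{13}$$
Its coefficient is $(-2\pi i)^{\sum r_a}/\big(r!\,(k-r)!^2(d-k)!^2\big)$.

Fix $r$. The expression (12) and the contours do not depend on $k$, and they are colour-symmetric in $\bar t$ and $\bar s$. Symmetrizing and summing over $k$ therefore turns (13) into
$$(\bar D*D)(\bar t,\bar s;\mu-2hd),$$
with coefficient $(-2\pi i)^{\sum r_a}/(r!\,(d-r)!^2)$. By (9), this vanishes unless $r=d$. This proves (11).

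Both sides of (11) remain holomorphic in the parameters, away from the poles in $\mu$, as long as all $h_{aa'}\in\mathcal S$, the $b_r$ stay deep in $\mathcal S$, and $\varepsilon$ stays small. Join any $h^0$ with entries in $\mathcal S$ to a deep point by a segment, and choose $N$ large enough for the whole segment. Then (11) holds near $h^0$ as well.

### Step 4. Integration over $\mu$

By Lemma 3, parts 2 and 4,
$$|J_k(\mu)|\le C\,|G(\mu)|\,e^{C\|\mu\|}\prod_{\pm}\prod_{0\ne k'\le d}\operatorname{dist}\big(k'\cdot(\pm\mu+hk'),L\big)^{-1}.\tag{14}$$

In case (A), for almost every $\mu_0$ these distances are at least $C'(1+|\mu|)^{-3}$ on $M$, by the Borel–Cantelli lemma. Also $M$ is invariant under translation by $2hk$.

In case (B), for small $h$ the distances are bounded below on a fixed tube around $M$. Cauchy's theorem then allows translation by $2hk$.

In both cases the left side of (11) integrates to the left side of the theorem.

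For the right side, (1) and (2) give $\Gamma_3=\theta_0(\cdot,\sigma)\Gamma_1\Gamma_2$ in case (H). Hence
$$\Phi_1\Phi_2\,\mathcal E=\mathbf e\Big(-\sum_{\mathcal P}h_{xy}\Big)\Phi_3 ,$$
and (H) follows for the enlarged data.

In case (M), (1) and (3) give
$$\Gamma_3(y)=\text{const}\cdot e^{\pi i(q(y)+(y+y^2)/p)}\,\theta(y,p)\,\Gamma_1(y)\Gamma_2(y).$$
Hence
$$\Phi_1\Phi_2\,\mathcal E=\Phi_3\exp\Big(-\frac{\pi i}{3\tau p}\sum_{\mathcal P}\big(6h_{xy}(x-y)^2+P(h_{xy})\big)\Big).$$
Let $T\in\mathbb C^I$ be the vector of colour sums of the integration variables in (11). Balance gives
$$\sum_{\mathcal P}h_{xy}(x-y)^2=-T\cdot hT-2T\cdot Z+\sum_r(d\cdot b_r)z_r^2 .$$
Completing the square gives
$$\int_MG(\mu)\,\mathbf e(-\mu\cdot T/p)\,d\mu=\mathcal G\;\mathbf e\Big(\frac{(p\lambda-\nu-2Z)\cdot T-T\cdot hT}{\tau p}\Big).$$
In the product, the terms $T\cdot hT$ and $T\cdot Z$ cancel. What remains is (M) for the enlarged data.

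### Step 5. Removing the auxiliary sites

Keep $N$, the sites, and the original $f,g$ fixed. Let $b_1,\dots,b_n$ vary freely.

In case (A), keep $h$ fixed. In case (B), let $h$ vary over the small matrices with $\operatorname{Im}(h/c\varpi^2)$ negative definite; this is equivalent to the condition in (B). That set is convex. It contains matrices with all entries in $\mathcal S$, namely $y$ times a small positive definite matrix with positive entries, where $y$ is as in (B). So the identity has been proved on a nonempty open subset of a convex parameter domain.

Apply Lemma 5 to the three pairings. An auxiliary site contributes the edges $\Gamma(x+\varepsilon_a)\Gamma(\varepsilon_a-x+\rho)$, where $x=t_i-z_0$. Here $\rho$ equals $\sigma$, $\sigma_2$ and $\omega'+\omega''$ in the first, second and third pairing respectively.

Near regular points, Lemmas 3 and 5 give the bound (14) for the $\mu$-integrand, locally uniformly. So both sides are holomorphic on the set of regular points. This set is the complement of a locally finite union of hyperplanes, hence connected. The identity therefore holds on all of it.

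The original balanced generic data, where $\varepsilon=0$, form a regular point:

- A cycle with no auxiliary edge is regular by hypothesis.
- A cycle with one auxiliary edge is regular because $z_0$ is generic.
- A cycle with two auxiliary edges has weight $\rho$ plus a sum of entries of $h$. After division by $\omega$ this has positive imaginary part, because $h$ is in $\mathcal S$ or is small.

At $\varepsilon=0$ the auxiliary factors in each integrand multiply to $1$. The integrals with and without auxiliary sites then agree for large weights, and hence so do their continuations. This proves the theorem for generic data.

### Step 6. Admissible data

Admissible balanced data are limits of generic balanced data. To see this, vary $z$ and the $b_r$, and in case (B) also $h$, preserving balance.

In case (B), every cycle weight is a nonconstant linear function. This needs checking only for $n=1$ and a cycle through the site. There $b_1=-hd$, and the coefficient of $h_{aa}$ is at most $-d_a+(d_a-1)<0$, where $a$ is the colour of $x_1$.

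In case (A), the constant cycle weights are nonzero multiples of $h$. Admissibility places them outside $\mathbb Z+\mathbb Z\tau+\mathbb Zp$.

For $f,g\in\mathcal W$, Lemma 6 and the bound (14) show that both sides are continuous at admissible data. This completes the proof. ∎

## 6. The case of $\mathfrak{sl}_2$

Let $|I|=1$, $h=-2\eta$ and $b_r=\eta\Lambda_r$. For $\mathbf i\in\mathbb N^n$ with $\sum i_r=m$, put
$$\mu_r=\mu+2\sum_{l<r}(b_l+hi_l),\qquad\kappa_r=\mu_r+b_r+hi_r .$$
Define
$$w_{\mathbf i}^\vee(t;\mu)=\sum\ \prod_{r<l}\zeta(t^{(r)}\cup z_r,\,t^{(l)}\cup z_l)\ \prod_r\prod_{x\in t^{(r)}}\frac{\theta(x-z_r+\kappa_r)}{\theta(x-z_r)} .$$
The sum is over splittings of $t$ into sets $t^{(r)}$ of size $i_r$. Define $w_{\mathbf i}(t;-\mu)$ by exchanging the two arguments of $\zeta$ and replacing $\kappa_r$ by $-\kappa_r$. Finally, put
$$Q_{\mathbf i}(\mu)=\prod_r\prod_{l=1}^{i_r}\frac{\theta'(0)\,\theta(lh)\,\theta(2b_r+(l-1)h)}{\theta(h)\,\theta(\mu_r+lh)\,\theta(\mu_r+2b_r+(i_r+l-1)h)} .$$

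This $Q$ is the Shapovalov form of [FV1, §3.1]. For balanced data, the weight functions $\omega_{\mathbf i},\omega_{\mathbf i}^\vee$ of [FV1, §2.2] are $w_{\mathbf i},w_{\mathbf i}^\vee$ divided by $\zeta(z,t)\prod_{i<j}\zeta(t_j,t_i)$. Their phase function is built from $\Omega_a(x)=\Gamma(x+a)/\Gamma(x-a)$, and (1) gives
$$\frac{\Gamma(x+a)\Gamma(a-x)}{\Gamma(x)\Gamma(-x)}=\Omega_a(x)\,\frac{\theta(x,\tau)\,\theta(x,p)}{\theta(x-a,\tau)\,\theta(x-a,p)} .$$
So their universal hypergeometric function is
$$u_{\mathbf{ij}}(\lambda,\mu,\tau,p,\eta)=m!\,e^{-\pi i\lambda\mu/2\eta}\,\langle w_{\mathbf i}(\lambda),w_{\mathbf j}^\vee(\mu)\rangle_{1;\tau,p},\tag{15}$$
where $w_{\mathbf i}$ has modulus $\tau$ and $w_{\mathbf j}^\vee$ has modulus $p$.

As in [TV], let $t_{\mathbf i}$ be the union of the *strings* $\{z_r+b_r+lh:0\le l<i_r\}$. Near $t_{\mathbf i}$ use coordinates $y_1,\dots,y_m$: take $x-z_r-b_r$ for the first variable $x$ of a string, and $x-x^--h$ for a variable $x$ with predecessor $x^-$. Let $\mathcal E'(\mathbf i)$ be the value of $\mathcal E/\prod y_j$ at $t_{\mathbf i}$. It is finite and nonzero for generic parameters.

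**Proposition 7.** With or without balance,
$$K_z(t_{\mathbf i},t_{\mathbf j};\mu)=(-1)^m\,\delta_{\mathbf{ij}}\,\mathcal E'(\mathbf i),\tag{16}$$
$$K_z(t,s;\mu)=\sum_{\mathbf i}w_{\mathbf i}^\vee(t;\mu)\,Q_{\mathbf i}(\mu)\,w_{\mathbf i}(s;-\mu).\tag{17}$$

*Proof.* We may assume the parameters generic. At $t=t_{\mathbf i}$, the factor $\zeta(z,t'')\zeta(t',t'')$ vanishes unless $t''$ is empty. Hence
$$K_z(t_{\mathbf i},s)=D(t_{\mathbf i},s)\,\zeta(t_{\mathbf i},z)\,\zeta(z,s).$$
Specialize the variables $s$ one at a time along the strings of $t_{\mathbf j}$, each string in increasing order. At each step one explicit factor has a simple zero. It comes from $\zeta(z,s)$, or from the factor $\zeta(x,\hat s)$ produced by (8) at the preceding step.

The limit therefore vanishes unless $D$ has a pole there, that is, unless the point belongs to $t_{\mathbf i}$. This forces $\mathbf i=\mathbf j$. In that case (8) collects every factor of $\mathcal E$ once, with each vanishing factor divided by $-y_j$. This proves (16).

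By (9), it suffices to prove (17) for $n=1$. Then the spaces $W$ are one-dimensional, since each variable has only one simple pole. So the two sides are proportional, and we compare them at $t=s=t_{(m)}$. Telescoping gives
$$\mathcal E'=\prod_{l=1}^m\frac{\theta'(0)\,\theta(lh)\,\theta(2b+(l-1)h)}{\theta(h)\,\theta(b+(l-1)h)^2},\qquad w^\vee w=(-1)^m\prod_{l=1}^m\frac{\theta(\mu+lh)\,\theta(\mu+2b+(m+l-1)h)}{\theta(b+(l-1)h)^2}.$$
Thus $Q\,w^\vee w=(-1)^m\mathcal E'$, as required. ∎

**Proof of Theorem 1(a).** Apply Theorem 2(H), with a cycle of kind (A), to $f=w_{\mathbf i}(\lambda)$ and $g=w_{\mathbf j}^\vee(\nu)$. Use (15), (17) and
$$\alpha(\lambda)\alpha(\mu)\alpha(\nu)\,e^{-\pi i(\lambda-\nu)\mu/2\eta}=G(\mu)\,e^{-\pi i\lambda\nu/2\eta},\qquad\sum_{\mathcal P}h_{xy}=\eta m(m+1),\qquad\mathcal G=\frac{2\eta}{\sqrt{i\eta}} .$$
Here $M$ is oriented along $\eta$ and the square root is the principal one. ∎

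## 7. Proof of Theorem 1(b)

Take $\sigma=p$. Replacing $\eta$ by $-\eta$ exchanges $w$ with $w^\vee$, and exchanges the arguments of $\zeta$. Let $\Phi^-$ and $\langle\ ,\ \rangle^-$ refer to the weights $-h,-b_r$. Put $f=w_{\mathbf i}(\lambda)$ and $g=w_{\mathbf j}^\vee(\nu)$, both of modulus $\tau$.

For a kernel $A=\sum A'\otimes A''$, write $[A]=\sum\langle f,A'\rangle\langle g,A''\rangle^-$. By (15) and (17), the integrand in (b) is $(m!)^2J(\mu)$, where
$$J(\mu)=\mathbf e(\ell\mu)\,[K(\mu)] .$$
We move the contour to infinity, in the spirit of [CE]. Assume $h\notin\mathbb QL$.

### The residues in $\mu$ cancel in pairs

By Lemma 3, the poles of $J$ are simple. They lie at pairs of points $\mu_*$ and $\mu^*=\mu_*+2hj$, where $j(\mu_*+hj)\in L$ and $1\le j\le m$.

Let $R$ be the residue at $\mu_*$ of $D$ in type $j$. In smaller types $D$ is regular at $\mu_*$. So $R$ is entire in $t,s$ by (8). Its multipliers show that $R=0$ unless $\mu_*+hj\in L$. In that case $R$ is a multiple of $X_l(t)X_{-l}(s)$ for some integer $l$.

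In every type, $\operatorname{Res}_{\mu_*}D=R*D$. Indeed, both sides satisfy the recursion (8), and the vanishing principle applies in types larger than $j$. Taking the residue of $D*\bar D=1$ in type $j$ gives $\operatorname{Res}_{\mu_*}\bar D=-R$ in that type.

Let $K^\circ$ be the component of $K_z(\mu^*)$ of type $m-j$. The preceding paragraph and the symmetry $K(t,s;\mu)=K(s,t;-\mu)$ give
$$\operatorname{Res}_{\mu_*}K=R*K^\circ,\qquad\operatorname{Res}_{\mu^*}K=-K^\circ*R .$$

Let $B(t'')$ be a weight function in $m-j$ variables. For large weights, use (5) and shift the $j$ contours of $t'$ by $\tau$. This gives
$$\Big\langle f,\sum X_l(t')B(t'')\zeta(z\cup t'',t')\Big\rangle=\mathbf e\big(j(l\tau-\lambda)\big)\Big\langle f,\sum X_l(t')B(t'')\zeta(t',z\cup t'')\Big\rangle .$$
By Lemma 5, this holds for all generic weights. Apply it to both pairings. Since $\lambda+\nu=2h\ell$, we obtain
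$$[K^\circ*R]=\mathbf e(-2hj\ell)\,[R*K^\circ].$$
Hence the residues of $J$ at $\mu_*$ and $\mu^*$ cancel.

All poles of $J$ lie in $L\pm jh$ with $j\le m$. So when $m|\operatorname{Im}h|<\operatorname{Im}p/2$, the contour may be translated by any integer multiple of $p$. Both sides of (b) are meromorphic in the parameters in this range. We may therefore assume that $h$, the $b_r$ and the $\operatorname{Im}z_r$ are small.

### Asymptotics

Let $\Phi'(\mathbf l)$ be the value of $\Phi\prod y_j$ at $t_{\mathbf l}$. We claim that for a weight function $w$, as $N\to+\infty$,
$$\langle f,X_Nw\rangle=(2\pi i)^m\sum_{\mathbf l}\Phi'(\mathbf l)\,(fwX_N)(t_{\mathbf l})+O(e^{-\delta_*N}).\tag{18}$$
Here $\delta_*>0$ is independent of the small parameters.

Start with weights of positive imaginary part. Put $\xi(x)=\sin\pi(x+h)/\sin\pi x$. The sum of $\prod_{i<j}\xi(t_j-t_i)$ over all permutations of $t$ is the constant $c_m=\prod_{j\le m}\sin(\pi jh)/\sin\pi h$ [M, III (1.4)]. So we may replace the factor $1/m!$ in the pairing by $c_m^{-1}\prod_{i<j}\xi(t_j-t_i)$.

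In a fixed strip around the real axis, the remaining poles are $t_j=z_r\pm b_r$ and $t_j=t_i+h$ for $i<j$. Move $t_1,\dots,t_m$, in this order, up to fixed lines $\operatorname{Im}t_j=\delta_j$ in that strip, where $\delta_1>\dots>\delta_m>0$.

The zeros at $t_i=t_j$ leave only those residues that start a string or extend it by its next point. For each $\mathbf l$, the full residues are summed over the orderings that list each string increasingly. The inserted factor vanishes for all other orderings, so its values sum to $1$. This gives the main term of (18).

Every other term has a variable on one of the fixed lines, and so is $O(e^{-\delta_*N})$. All terms are meromorphic in the small weights. Hence (18) holds for generic small weights of either sign.

Moving the contours down instead gives the analogous formula for $\langle g,X_{-N}w\rangle^-$. It involves the same points $t_{\mathbf l}$ and the factor $(-2\pi i)^m$.

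### Conclusion

By Lemma 3, $K(\mu-Np)=X_N(t)X_{-N}(s)K(\mu)$. By (1), $\Phi\Phi^-=1/(\mathcal E_\tau\mathcal E_p)$, where the subscript shows the modulus. Since the parameters are small, the main terms in (18) grow more slowly than the errors decay. Combining (18) with (16) gives, uniformly on the contour,
$$[K(\mu-Np)]\longrightarrow(2\pi)^{2m}\sum_{\mathbf l}\frac{f(t_{\mathbf l})\,g(t_{\mathbf l})}{(-1)^m\,\mathcal E'_\tau(\mathbf l)} .\tag{19}$$

If $\ell<0$, then $\mathbf e(\ell(\mu-Np))\to0$, so the integral vanishes.

If $\ell>0$, move the contour by $+Np$ instead. The reflected strings $z_r-b_r-lh$ now appear. The proof of (16), with $t'$ empty in place of $t''$, shows that $K$ is diagonal on them too. So $[K(\mu+Np)]$ is bounded, and the integral again vanishes.

If $\ell=0$, the integral of $J$ equals the right side of (19). For modulus $\tau$, equations (16) and (17) say that
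$$\sum_{\mathbf i}w_{\mathbf i}^\vee(t_{\mathbf l};\nu)\,Q_{\mathbf i}(\nu)\,w_{\mathbf i}(t_{\mathbf l'};-\nu)=(-1)^m\,\delta_{\mathbf{ll}'}\,\mathcal E'_\tau(\mathbf l).$$
This is an identity between square matrices. Inverting it shows that the sum in (19) equals $\delta_{\mathbf{ij}}/Q_{\mathbf j}(\nu,\tau)$. ∎
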